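\documentclass[a4paper, 11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sd}{\bigtriangleup}
\newcommand{\act}{\curvearrowright}

\begin{document}

\title{Stable actions, crossed representations and group extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the countable groups that are stable in the sense of Jones-Schmidt, in terms of unitary representations graded by the group.
We then extend Kida's theorem on central extensions to every normal subgroup $N$ of a countable group $G$ for which the action $G\ltimes N\act N$ is amenable: $G$ is stable if and only if $G/N$ is stable or the pair $(G, N)$ does not have property (T).
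We also show that all inner amenable groups with the Haagerup property are stable, and that Kida's theorem fails for general 2-cocycles of equivalence relations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Let $\calr_0$ be the ergodic hyperfinite equivalence relation of type $\mathrm{II}_1$.
A discrete measured groupoid $\calg$ is \textit{stable} if $\calg \simeq \calg \times \calr_0$, and a probability-measure-preserving (p.m.p.)\ action is \textit{stable} if its transformation-groupoid is.
A countable group is \textit{stable} if it has a free, ergodic, p.m.p.\ and stable action.
The problem of deciding which groups are stable goes back to Jones-Schmidt \cite{js}.
They proved that inner amenability is necessary, and Kida \cite{kida-inn} showed that it is not sufficient, even for ICC groups.

Answers are known for special classes.
For a central subgroup $C$ of $G$, Kida \cite{kida-srt}, \cite{kida-sce} proved that $G$ is stable exactly when $G/C$ is stable or $(G, C)$ does not have property (T).
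Tucker-Drob \cite{td} settled the case of linear groups, and Kida and Tucker-Drob \cite{ktd} proved invariance under virtual isomorphism.
Further examples, such as those in \cite{kida-stab}, \cite{kerr-td} and \cite{li}, were obtained by constructing actions adapted to the groups in question.
We give a criterion valid for all countable groups, and use it to answer the two questions left open in \cite[Remarks 1.3 and 1.4]{kida-sce}.

A \textit{crossed representation} of $G$ is a unitary representation $\rho$ of $G$ on a Hilbert space with an orthogonal decomposition $\calh =\bigoplus_{h\in G}\calh_h$ such that $\rho(g)\calh_h=\calh_{ghg^{-1}}$ for all $g, h\in G$.
Its \textit{twist} is the unitary $\Theta$ that acts on $\calh_h$ by $\rho(h)$.
In algebra, these are known as modules over the quantum double of $G$ and their ribbon twist (see \cite{dpr}).
A sequence $(\xi_n)_n$ in $\calh$ is \textit{asymptotically invariant (a.i.)} if $\Vert \rho(g)\xi_n-\xi_n\Vert \to 0$ for every $g\in G$.
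The twist fixes every invariant vector.
Stability turns out to be the failure of the approximate form of this fact.

\begin{thm}\label{thm-char}
A countable group $G$ is stable if and only if some crossed representation of $G$ has an a.i.\ sequence of unit vectors $(\xi_n)_n$ such that $\Vert \Theta \xi_n-\xi_n\Vert$ does not converge to $0$.
\end{thm}

Let $N$ be a normal subgroup of $G$, and let $G\ltimes N$ act on the set $N$, with $G$ acting by conjugation and $N$ by left translation.
This action is called \textit{amenable} if it has an invariant mean.
This holds when $N$ is central or finite.
It also holds for the AC-center of $G$, which contains the FC-center, and there is a largest $N$ for which it holds, the \textit{inner radical} of $G$ (\cite[Theorem 13]{td}).
Kida \cite[Remark 1.4]{kida-sce} asked how stability of $G$, stability of $G/N$ and property (T) of $(G, N)$ are related for such $N$.

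\begin{thm}\label{thm-ext}
Let $1\to N\to G\stackrel{q}{\to}\Gamma \to 1$ be an exact sequence of countable groups such that the action $G\ltimes N\act N$ is amenable.
Let $\Gamma \act (X, \mu)$ be an ergodic p.m.p.\ action, and let $G$ act on $X$ through $q$.
Then the following assertions hold:
\begin{enumerate}
\item[(i)] The action $G\act X$ has a free, ergodic and stable p.m.p.\ extension if and only if the action $\Gamma \act X$ has an ergodic and stable p.m.p.\ extension or the pair $(G, N)$ does not have property (T).
\item[(ii)] If the action $\Gamma \act X$ is stable, then the action $G\act X$ also has an ergodic and stable p.m.p.\ extension on which every element of $N$ central in $G$ acts trivially.
\end{enumerate}
\end{thm}

For $N$ central and $\Gamma \act X$ free, assertion (ii) is \cite[Theorem 1.1]{kida-sce}.
Taking $X$ to be a point in assertion (i), we obtain the following:

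\begin{cor}\label{cor-ext}
Let $N$ be a normal subgroup of a countable group $G$ such that the action $G\ltimes N\act N$ is amenable.
Then $G$ is stable if and only if $G/N$ is stable or the pair $(G, N)$ does not have property (T).
\end{cor}

The quotient of a linear group by its inner radical is not inner amenable (\cite[Theorem 13]{td}), so this contains Tucker-Drob's characterization \cite[Theorem 16]{td} as well as Kida's.
Theorem \ref{thm-char} has other short consequences:

\begin{cor}\label{cor-app}
For countable groups, the following assertions hold:
\begin{enumerate}
\item[(i)] Every inner amenable group with the Haagerup property is stable.
\item[(ii)] Every group having a stable co-amenable subgroup is stable.
\item[(iii)] The group $G_1\times G_2$ is stable if and only if $G_1$ or $G_2$ is stable.
\end{enumerate}
\end{cor}

Assertion (i) was known for groups with infinite center (\cite{kida-srt}), and more generally for asymptotically commutative groups (\cite[Theorem 18]{td}).
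The precursors of assertion (ii), \cite[Theorem 17]{td} and \cite[Theorem 4.4]{kerr-td}, require stability of the subgroup to be witnessed inside an action of the ambient group.

The question in \cite[Remark 1.3]{kida-sce} is whether the theorem on central extensions holds for arbitrary 2-cocycles of a stable equivalence relation.
The answer is negative.

\begin{thm}\label{thm-coc}
There exist a stable equivalence relation $\calr$, arising from a free ergodic p.m.p.\ action, and a 2-cocycle $\sigma \in Z^2(\calr, \Z /2\Z)$ with the following property:
For every p.m.p.\ action $\calr \act (Z, \zeta)$, with associated equivalence relation $\tilde{\calr}$ on $Z$, the central extension of $\tilde{\calr}$ given by $\sigma$ is not stable.
\end{thm}

\begin{rem}
In Corollary \ref{cor-ext}, it is not enough to assume that $N$ is abelian.
Let $N=\Z[1/2]^3$, $H=\mathit{SL}_3(\Z[1/2])\ltimes N$ and $G=(\mathit{SL}_3(\Z[1/2])\times \Z)\ltimes N$, where $1\in \Z$ acts by the scalar $2$.
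Then $G/N$ is stable.
The group $H$ has property (T) and all $H$-conjugacy classes in $G\setminus \{ e\}$ are infinite, so $G$ is not even inner amenable.
\end{rem}

The Jones-Schmidt criterion asks for elements of the full group that almost commute with $G$, move an almost invariant set, and act almost trivially on the space.
Our main step is Theorem \ref{thm-lim}.
It shows that the last requirement can be dropped if we are allowed to change the action.
The other two requirements can then be met by a random choice.

Section \ref{sec-pre} restates the Jones-Schmidt criterion and prepares two auxiliary actions.
Section \ref{sec-lim} contains the main step.
Theorems \ref{thm-char}, \ref{thm-ext} and \ref{thm-coc} are proved in Sections \ref{sec-char}, \ref{sec-ext} and \ref{sec-coc}, respectively.
Groups acting on probability spaces are countable, probability spaces are standard, Hilbert spaces are separable, and null sets are ignored.

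\section{Preliminaries}\label{sec-pre}

\subsection{Stability and flips}

Let $G\act (X, \mu)$ be a p.m.p.\ action.
The groupoid $G\ltimes X$ is the set $G\times X$, where $(h, x)$ has source $s(h, x)=x$ and range $r(h, x)=hx$.
For $v\subset G\times X$, let $|v|$ be its measure for the product of the counting measure and $\mu$.
This measure is preserved by the action
\[g\cdot (h, x)=(ghg^{-1}, gx).\]
The full group $[G\ltimes X]$ consists of the measurable maps $U\colon X\to G$ for which $U^\circ (x)=U(x)x$ defines an automorphism of $X$.

\begin{thm}[{\cite[Theorem 3.4]{js}, \cite[Theorem 3.1]{kida-srt}}]\label{thm-js}
An ergodic p.m.p.\ action $G\act (X, \mu)$ is stable if and only if there are $U_n\in [G\ltimes X]$ and measurable sets $A_n\subset X$ such that
\begin{enumerate}
\item[(a)] $\mu(U_n^\circ B\sd B)\to 0$ for every measurable $B\subset X$;
\item[(b)] $\mu(\{ \, x\mid U_n(gx)\neq gU_n(x)g^{-1}\, \})\to 0$ and $\mu(gA_n\sd A_n)\to 0$ for every $g\in G$; and
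\item[(c)] $\mu(U_n^\circ A_n\sd A_n)$ does not converge to $0$.
\end{enumerate}
\end{thm}

That it suffices in (b) to test against $G$, rather than the whole full group, is explained in \cite[\S 3.1]{kida-srt} and \cite[Lemma 2.3]{kida-sce}.

A measurable set $v\subset G\times X$ is called a \textit{flip} if $s$ and $r$ are injective on $v$ and $s(v)\cap r(v)=\emptyset$.
Then $|v|=\mu(s(v))=\mu(r(v))$.
For a measurable map $\varphi$ from $X$ into a countable set, we put
\[v[\varphi]=\{ \, (h, x)\in v\mid \varphi(hx)\neq \varphi(x)\, \}.\]
We consider the following conditions on a sequence of flips $(v_n)_n$:
\begin{enumerate}
\item[(F1)] $\liminf_n|v_n|>0$.
\item[(F2)] $|g\cdot v_n\sd v_n|\to 0$ for every $g\in G$.
\item[(F3)] $|v_n[1_B]|\to 0$ for every measurable $B\subset X$.
\end{enumerate}
These also make sense if each $v_n$ is a flip of some extension of $X$, depending on $n$.
The set $B$ is then still a subset of $X$, and we speak of (F3) \textit{over $X$}.
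Since $|v[1_B]|\leq |v[1_{B'}]|+2\mu(B\sd B')$, it suffices to check (F3) on a generating algebra.
Condition (F3) implies $|v_n[\varphi]|\to 0$ for every $\varphi$ as above, because finitely many level sets of $\varphi$ cover all but a small part of $X$.

\begin{lem}\label{lem-flip}
The following assertions hold:
\begin{enumerate}
\item[(i)] Every ergodic stable p.m.p.\ action has flips satisfying {\rm (F1)--(F3)}.
\item[(ii)] Let $G\act (Z, \zeta)$ be a p.m.p.\ action with ergodic decomposition $\zeta =\int \zeta_t\, dt$.
If it has flips satisfying {\rm (F1)--(F3)}, then $G\act (Z, \zeta_t)$ is stable for all $t$ in a set of positive measure.
\item[(iii)] If $G\act (Z, \zeta)$ is an extension of an ergodic action $G\act (X, \mu)$, then so is almost every ergodic component.
\end{enumerate}
\end{lem}

\begin{proof}
For assertion (i), take $U_n$ and $A_n$ from Theorem \ref{thm-js} and set
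\[v_n=\{ \, (U_n(x), x)\mid x\in A_n,\ U_n^\circ x\notin A_n\, \}.\]
This is a flip of measure $\mu(U_n^\circ A_n\sd A_n)/2$, so (F1) holds along a subsequence.
The flip $g\cdot v_n$ is obtained in the same way from the map $x\mapsto gU_n(g^{-1}x)g^{-1}$ and the set $gA_n$.
Hence (b) gives (F2), and (a) gives (F3).

We prove assertion (ii).
Write $|\cdot |_t$ for the measure defined by $\zeta_t$, and fix a countable algebra generating the Borel sets of $Z$.
After passing to a subsequence, for a.e.\ $t$ we have $|g\cdot v_n\sd v_n|_t\to 0$ for all $g$ and $|v_n[1_B]|_t\to 0$ for all $B$ in that algebra.
By Fatou's lemma, $\limsup_n|v_n|_t>0$ on a set of positive measure.
Fix $t$ with all these properties.
Put $A_n=s(v_n)$.
Define $U_n(z)=h$ and $U_n(hz)=h^{-1}$ for $(h, z)\in v_n$, and $U_n=e$ elsewhere.
Then
\[\zeta_t(U_n^\circ B\sd B)=2|v_n[1_B]|_t,\quad \zeta_t(U_n^\circ A_n\sd A_n)=2|v_n|_t\]
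and $\zeta_t(gA_n\sd A_n)\leq |g\cdot v_n\sd v_n|_t$.
Moreover $U_n(gz)=gU_n(z)g^{-1}$ unless $z$ is the source or range of an element of $v_n\sd g^{-1}\cdot v_n$.
Theorem \ref{thm-js} therefore applies.

For assertion (iii), let $B\subset X$.
The projection of $1_B$ to the invariant vectors of $L^2(Z)$ lies in the closed convex hull of its orbit, and hence in $L^2(X)$.
It is thus the constant $\mu(B)$, that is, $\zeta_t(B)=\mu(B)$ for a.e.\ $t$.
\end{proof}

\subsection{Random choice of group elements}

Let $(Y_G, \lambda)$ be the space $(0, \infty)^G$ with the product of the exponential distributions of mean $1$.
Let $G$ act on it by $(gy)_h=y_{g^{-1}hg}$.
The center of $G$ acts trivially.
Bernoulli shifts over the conjugation action are also used in \cite[Section 9]{kec} to produce central sequences.

Let $\nu$ be a probability measure on $G$, and put $(g\cdot \nu)(h)=\nu(g^{-1}hg)$.
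Let $M_\nu(y)$ be the element $h$ of the support of $\nu$ that minimizes $y_h/\nu(h)$.
It exists for a.e.\ $y$ by the Borel-Cantelli lemma, and is a.e.\ unique.
This simultaneous coupling of all $\nu$ is well known in probability (see \cite{as}).
We set
\[S(\nu)=\{ \, (h, y)\in G\times Y_G\mid M_\nu(y)=M_\nu(hy)=h\, \}.\]

\begin{lem}\label{lem-clock}
For probability measures $\nu$, $\nu'$ on $G$, the following assertions hold:
\begin{enumerate}
\item[(i)] The maps $s$ and $r$ are injective on $S(\nu)$, and $g\cdot S(\nu)=S(g\cdot \nu)$ for $g\in G$.
\item[(ii)] For $h\in G$, we have $\nu(h)/2\leq \lambda(\{ \, y\mid (h, y)\in S(\nu)\, \})\leq \nu(h)$.
\item[(iii)] We have $|S(\nu)\sd S(\nu')|\leq 4\Vert \nu -\nu'\Vert_1$.
\end{enumerate}
\end{lem}

\begin{proof}
If $(h, y)\in S(\nu)$, then each of $y$ and $hy$ determines $h$.
Together with the equation $M_{g\cdot \nu}(gy)=gM_\nu(y)g^{-1}$, this proves assertion (i).

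Put $d=\Vert \nu -\nu'\Vert_1/2\leq 1$, and suppose that $\nu(h), \nu'(h)>0$.
Conditioning on $y_h$, we obtain
\begin{equation}\label{eq-clock}
\lambda(\{ M_\nu =M_{\nu'}=h\})=\Biggl( \sum_{k\in G}\max \biggl\{ \frac{\nu(k)}{\nu(h)}, \frac{\nu'(k)}{\nu'(h)}\biggr\} \Biggr)^{-1}\geq \frac{\min \{ \nu(h), \nu'(h)\}}{1+d}.
\end{equation}
The case $\nu'=\nu$ shows that $M_\nu$ has distribution $\nu$.
Next take $\nu'=h^{-1}\cdot \nu$.
Then $\nu'(h)=\nu(h)$, and $M_\nu(hy)=h$ if and only if $M_{\nu'}(y)=h$.
Assertion (ii) follows.

Summing (\ref{eq-clock}) over $h$ gives $\lambda(\{ M_\nu \neq M_{\nu'}\})\leq 1-(1-d)/(1+d)\leq 2d$.
The graphs $P(\nu)=\{ (M_\nu(y), y)\mid y\in Y_G\}$ thus satisfy $|P(\nu)\sd P(\nu')|\leq 4d$.
The set $S(\nu)$ is the intersection of $P(\nu)$ with its inverse image under the measure-preserving bijection $(h, y)\mapsto (h, hy)$.
Assertion (iii) follows.
\end{proof}

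\subsection{Gaussian actions}

Let $(\rho, \calh)$ be a unitary representation of $G$, and let $G\act (\Omega, \eta)$ be the Gaussian action of its realification (\cite[Appendix A.7]{bhv}).
For non-zero $\xi \in \calh$, put $\bar{\xi}=\xi /\Vert \xi \Vert$, and let $B(\xi)\subset \Omega$ be the set where the Gaussian variable attached to $\xi$ is positive.
These are the sets used by Connes-Weiss \cite{cw}.
We have $gB(\xi)=B(\rho(g)\xi)$ and $\eta(B(\xi)\sd B(\xi'))=\pi^{-1}\arccos \mathrm{Re}\, \langle \bar{\xi}, \bar{\xi}'\rangle$.
Comparing arcs with chords gives
\begin{equation}\label{eq-gauss}
\frac{1}{\pi}\Vert \bar{\xi}-\bar{\xi}'\Vert \leq \eta(B(\xi)\sd B(\xi'))\leq \frac{1}{2}\Vert \bar{\xi}-\bar{\xi}'\Vert.
\end{equation}

\section{Construction of stable extensions}\label{sec-lim}

\begin{thm}\label{thm-lim}
Let $G\act (X, \mu)$ be an ergodic p.m.p.\ action.
For $n\in \N$, let $G\act (Y_n, \lambda_n)$ be a p.m.p.\ action and $v_n$ a flip of the diagonal action on $X\times Y_n$.
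Suppose that $(v_n)_n$ satisfies {\rm (F1)}, {\rm (F2)}, and {\rm (F3)} over $X$.
Then the action $G\act X$ has a free, ergodic and stable p.m.p.\ extension.

If $C$ is a central subgroup of $G$ acting trivially on $X$ and on every $Y_n$, then there is also an ergodic and stable p.m.p.\ extension on which $C$ acts trivially.
\end{thm}

When $X$ is a point, condition (F3) over $X$ is empty.
As in \cite{kida-sce}, we will build an infinite product on which each flip fixes the coordinates introduced before it.
We achieve this by conjugating the diagonal action successively and passing to a limit, in the spirit of Anosov-Katok \cite{ak}.

Define $t_n\colon X\times Y_n\to G$ by $t_n(x, y)=h$ if $(h, x, y)\in v_n$, and $t_n=e$ outside $s(v_n)$.
Define $\Phi_n\colon G\ltimes (X\times Y_n)\to G\ltimes X$ by
\[\Phi_n(g, x, y)=\bigl( t_n(gx, gy)\, g\, t_n(x, y)^{-1},\ t_n(x, y)x\bigr).\]

\begin{lem}\label{lem-phi}
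With the above notation, the following assertions hold:
\begin{enumerate}
\item[(i)] The map $\Phi_n$ is a groupoid homomorphism sending every element of $v_n$ to a unit.
\item[(ii)] Let $g\in G$ and let $\varphi$ be a measurable map from $G\times X$ into a countable set.
Then the measure of $\{ \, (x, y)\mid \varphi(\Phi_n(g, x, y))\neq \varphi(g, x)\, \}$ converges to $0$.
\item[(iii)] For $C$ as in Theorem \ref{thm-lim} and $c\in C$, we have $\Phi_n(c, x, y)\in \{ c\} \times X$.
\end{enumerate}
\end{lem}

\begin{proof}
The source of $\Phi_n(g, x, y)$ is $t_n(x, y)x$, its range is $t_n(gx, gy)gx$, and its first coordinate satisfies the cocycle identity.
Thus $\Phi_n$ is a homomorphism.
If $(h, x, y)\in v_n$, then $t_n(x, y)=h$, and $t_n(hx, hy)=e$ because $r(v_n)\cap s(v_n)=\emptyset$.
Assertion (i) follows.

Outside $s(v_n\sd g^{-1}\cdot v_n)$, we have $t_n(gx, gy)=gt_n(x, y)g^{-1}$ and hence $\Phi_n(g, x, y)=(g, t_n(x, y)x)$.
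The measure in assertion (ii) is therefore at most $|v_n\sd g^{-1}\cdot v_n|+|v_n[\varphi(g, \cdot)]|$, which tends to $0$.
Assertion (iii) is immediate from the definition.
\end{proof}

\noindent \textbf{A sequence of cocycles.}
We inductively choose integers $n(1)<n(2)<\cdots$ and finite sets $\{ e\} =F_1\subset F_2\subset \cdots$ exhausting $G$.
Let $W_k=Y_{n(1)}\times \cdots \times Y_{n(k)}$ with the product measure, and let $W_0$ be a point.
At the same time we define cocycles $\beta_k$ from $G\ltimes X$ into the group of measure-preserving automorphisms of $W_k$.
They will have the form
\begin{equation}\label{eq-b}
\beta_k(g, x)w=b_k(g, x, w)w
\end{equation}
for a measurable map $b_k\colon G\times X\times W_k\to G^k$, where $G^k$ acts on $W_k$ coordinatewise.

Let $\beta_0$ be trivial, and suppose that $\beta_{k-1}$ and $F_k$ are given.
For $n=n(k)$ to be chosen, set
\begin{equation}\label{eq-beta}
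\beta_k(g, x)(w, y)=\bigl( \beta_{k-1}(\Phi_n(g, x, y))w,\ gy\bigr) \quad \textrm{for}\ w\in W_{k-1},\ y\in Y_n.
\end{equation}
This transformation is a skew product, so it is a measure-preserving automorphism.
By Lemma \ref{lem-phi} (i), $\beta_k$ is a cocycle, and it again has the form (\ref{eq-b}).
Apply Lemma \ref{lem-phi} (ii) to $\varphi =b_{k-1}(\cdot, \cdot, w)$ for each $w$, and integrate over $w$.
This shows that if $n(k)$ is large enough, then outside a subset of $X\times W_k$ of measure less than $2^{-k}$, we have
\begin{equation}\label{eq-close}
\beta_k(g, x)(w, y)=(\beta_{k-1}(g, x)w, gy)\quad \textrm{for all}\ g\in F_k.
\end{equation}
Fix such an $n(k)$.
Then choose a finite set $F_{k+1}\supset F_k$ that contains the $k$-th term of an enumeration of $G$ and satisfies
\begin{equation}\label{eq-f}
|\{ \, (h, x, y)\in v_{n(k)}\mid h\notin F_{k+1}\, \}|<2^{-k}.
\end{equation}
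This completes the induction.
From now on we write $Y_k$ and $v_k$ for $Y_{n(k)}$ and $v_{n(k)}$.

\medskip

\noindent \textbf{The limit action.}
Let $Z=X\times \prod_kY_k$ with the product measure $\zeta$.
Define a p.m.p.\ action $\alpha_k$ of $G$ on $Z$ by
\[\alpha_k(g)(x, w, y_{k+1}, y_{k+2},\ldots)=(gx, \beta_k(g, x)w, gy_{k+1}, gy_{k+2},\ldots),\quad w\in W_k.\]
By (\ref{eq-close}), for each $g\in G$ the sequence $(\alpha_k(g))_k$ is Cauchy for the metric $d(S, T)=\zeta(\{ S\neq T\})$ on $\mathrm{Aut}(Z, \zeta)$.
This metric is complete and bi-invariant (\cite[Section 1]{kec}).
The limits $\alpha(g)$ therefore form a p.m.p.\ action $\alpha$, which extends the action on $X$.
By (\ref{eq-close}) again, there are sets $Z_k\subset Z$ with $\zeta(Z\setminus Z_k)\leq 2^{-k}$ such that
\begin{equation}\label{eq-agree}
\alpha(g)z=\alpha_k(g)z\quad \textrm{for all}\ g\in F_{k+1}\ \textrm{and}\ z\in Z_k.
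\end{equation}

\begin{lem}\label{lem-limit}
The action $\alpha$ has flips satisfying {\rm (F1)--(F3)}.
\end{lem}

\begin{proof}
The projection $Z\to X\times Y_k$ is equivariant for $\alpha_k$.
The inverse image $\hat{v}_k\subset G\times Z$ of $v_k$ is thus a flip for $\alpha_k$.
Put $v_k'=\hat{v}_k\cap (F_{k+1}\times Z_k)$.
By (\ref{eq-agree}), this is also a flip for $\alpha$.
By (\ref{eq-f}), we have $|\hat{v}_k\setminus v_k'|\leq 2^{1-k}$, which gives (F1).
For $g\in F_{k+1}$, the set $g\cdot v_k'$ is the same for $\alpha$ as for $\alpha_k$, and hence
\[|g\cdot v_k'\sd v_k'|\leq |g\cdot v_k\sd v_k|+2^{2-k}.\]
This gives (F2).

Let $(h, z)\in v_k'$.
By (\ref{eq-beta}) and Lemma \ref{lem-phi} (i), the points $z$ and $\alpha(h)z=\alpha_k(h)z$ have the same coordinate in $W_{k-1}$.
If $B\subset Z$ is the cylinder over $B_1\times B_2$ with $B_1\subset X$ and $B_2\subset W_j$, then for $k>j$ we obtain $|v_k'[1_B]|\leq |v_k[1_{B_1}]|\to 0$.
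Finite unions of such cylinders form a generating algebra, so (F3) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lim}]
By Lemmas \ref{lem-limit} and \ref{lem-flip}, the ergodic components of $\alpha$ in a set of positive measure are stable extensions of $X$.
By Lemma \ref{lem-phi} (iii) and induction, $C$ acts trivially under every $\alpha_k$, and hence under $\alpha$.
This proves the second assertion.

For the first, replace each $Y_n$ at the outset by its product with a free action, and $v_n$ by its inverse image.
Every $\alpha_k$ is then free.
By (\ref{eq-agree}), so is $\alpha$, and so is almost every ergodic component.
\end{proof}

\section{Proof of Theorem \ref{thm-char}}\label{sec-char}

Let $(\rho, \calh)$ be a crossed representation of $G$ with Gaussian action $G\act (\Omega, \eta)$.
For $\xi \in \calh$, let $\xi_h$ denote its component in $\calh_h$.
For a unit vector $\xi$, define a probability measure on $G$ by $\nu_\xi(h)=\Vert \xi_h\Vert^2$, and set
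\[v(\xi)=\{ \, (h, y, \omega)\in G\times Y_G\times \Omega \mid (h, y)\in S(\nu_\xi),\ \omega \in B(\xi_h),\ h\omega \notin B(\xi_h)\, \}.\]
Only elements $h$ with $\xi_h\neq 0$ occur here.

\begin{lem}\label{lem-vxi}
The set $v(\xi)$ is a flip of the action $G\act Y_G\times \Omega$.
For $g\in G$, we have
\[|v(\xi)|\geq \frac{1}{8\pi}\Vert \Theta \xi -\xi \Vert^2\quad \textrm{and}\quad |g\cdot v(\xi)\sd v(\xi)|\leq 9\Vert \rho(g)\xi -\xi \Vert.\]
\end{lem}

\begin{proof}
Put $\nu =\nu_\xi$.
The maps $s$ and $r$ are injective on $v(\xi)$ by Lemma \ref{lem-clock} (i).
The set of points $(y, \omega)$ with $\omega \in B(\xi_{M_\nu(y)})$ contains $s(v(\xi))$ and is disjoint from $r(v(\xi))$.
Thus $v(\xi)$ is a flip.
By (\ref{eq-gauss}), we have
\[\eta(B(\xi_h)\setminus h^{-1}B(\xi_h))\geq \frac{1}{2\pi}\Vert \rho(h)\bar{\xi}_h-\bar{\xi}_h\Vert \geq \frac{1}{4\pi}\Vert \rho(h)\bar{\xi}_h-\bar{\xi}_h\Vert^2,\]
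where $\bar{\xi}_h=\xi_h/\Vert \xi_h\Vert$.
Multiply by $\nu(h)/2$ and sum over $h$.
Lemma \ref{lem-clock} (ii) then gives the first inequality.

Put $\xi'=\rho(g)\xi$ and $\nu'=\nu_{\xi'}$.
Since $\xi'_{ghg^{-1}}=\rho(g)\xi_h$, we have $\nu'=g\cdot \nu$ and $g\cdot v(\xi)=v(\xi')$.
Suppose that $(h, y, \omega)\in v(\xi)\sd v(\xi')$.
Then either $(h, y)\in S(\nu)\sd S(\nu')$, or $(h, y)\in S(\nu)\cap S(\nu')$ and one of $\omega$, $h\omega$ lies in $B(\xi_h)\sd B(\xi_h')$.
By Lemma \ref{lem-clock} and (\ref{eq-gauss}),
\[|v(\xi)\sd v(\xi')|\leq 4\Vert \nu -\nu'\Vert_1+\sum_h\min \{ \nu(h), \nu'(h)\} \Vert \bar{\xi}_h-\bar{\xi}_h'\Vert,\]
where $h$ runs through the common support of $\nu$ and $\nu'$.
The Cauchy-Schwarz inequality gives $\Vert \nu -\nu'\Vert_1\leq 2\Vert \xi -\xi'\Vert$.
For non-zero vectors $a$ and $b$, we have $\Vert a-b\Vert^2\geq \Vert a\Vert \Vert b\Vert \Vert \bar{a}-\bar{b}\Vert^2$.
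The last sum is therefore at most $\sum_h\Vert \xi_h\Vert \Vert \xi_h-\xi_h'\Vert \leq \Vert \xi -\xi'\Vert$.
The second inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-char}]
Let $(\xi_n)_n$ be as in the theorem.
By Lemma \ref{lem-vxi}, a subsequence of $(v(\xi_n))_n$ satisfies (F1) and (F2).
Theorem \ref{thm-lim}, with $X$ a point, shows that $G$ is stable.

Conversely, let $G\act X$ be ergodic and stable, and take flips $v_n$ from Lemma \ref{lem-flip} (i).
The action of $G$ on $G\times X$ makes $L^2(G\times X)=\bigoplus_hL^2(\{ h\} \times X)$ a crossed representation.
The unit vectors $\xi_n=|v_n|^{-1/2}1_{v_n}$ form an a.i.\ sequence.
The function $\Theta \xi_n$ is supported on $\{ \, (h, hx)\mid (h, x)\in v_n\, \}$.
This set is disjoint from $v_n$ because $r(v_n)\cap s(v_n)=\emptyset$.
Hence $\Vert \Theta \xi_n-\xi_n\Vert =\sqrt{2}$.
\end{proof}

The next lemma is a convenient source of such vectors.

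\begin{lem}\label{lem-tensor}
Let $(\rho_0, \calk)$ be a unitary representation of $G$ with an a.i.\ sequence of unit vectors $(u_n)_n$.
Let $(\nu_j)_j$ be probability measures on $G$ such that for all $g\in G$ and $n\in \N$,
\[\Vert g\cdot \nu_j-\nu_j\Vert_1\to 0\quad \textrm{and}\quad \sum_h\nu_j(h)\langle \rho_0(h)u_n, u_n\rangle \to 0\quad \textrm{as}\ j\to \infty.\]
Then some crossed representation has an a.i.\ sequence of unit vectors $(\xi_n)_n$ such that $\langle \Theta \xi_n, \xi_n\rangle \to 0$ and each $\nu_{\xi_n}$ is one of the $\nu_j$.
\end{lem}

\begin{proof}
Let $\calh =\ell^2(G)\otimes \calk$, with $\calh_h=\delta_h\otimes \calk$ and $\rho(g)(\delta_h\otimes u)=\delta_{ghg^{-1}}\otimes \rho_0(g)u$.
For $\xi =\sqrt{\nu_j}\otimes u_n$, the number $\langle \Theta \xi, \xi \rangle$ is the sum in the statement.
Since $\Vert \sqrt{\nu}-\sqrt{\nu'}\Vert_2^2\leq \Vert \nu -\nu'\Vert_1$, we may take $\xi_n=\sqrt{\nu_{j(n)}}\otimes u_n$ with $j(n)$ growing fast enough.
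\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-app}]
We prove assertion (i).
The Haagerup property provides a representation $\rho_0$ that has an a.i.\ sequence of unit vectors and whose matrix coefficients vanish at infinity.
Inner amenability provides asymptotically conjugation-invariant probability measures $\nu_j$ tending to $0$ pointwise.
Lemma \ref{lem-tensor} and Theorem \ref{thm-char} apply.

We prove assertion (ii).
Let $H<G$ be stable and co-amenable.
Take a crossed representation $(\rho, \calh)$ of $H$ and an a.i.\ sequence of unit vectors with $\inf_j\Vert \Theta \xi_j-\xi_j\Vert >0$.
Choose a section $\sfs \colon G/H\to G$ and put $c(g, p)=\sfs(gp)^{-1}g\sfs(p)\in H$.
On $\ell^2(G/H)\otimes \calh$, consider the induced representation
\[\tilde{\rho}(g)(\delta_p\otimes \xi)=\delta_{gp}\otimes \rho(c(g, p))\xi,\]
and give $\delta_p\otimes \calh_h$ the degree $\sfs(p)h\sfs(p)^{-1}$.
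This is a crossed representation of $G$ with twist $1\otimes \Theta$.
Let $(f_n)_n$ be an a.i.\ sequence of finitely supported unit vectors in $\ell^2(G/H)$.
We have
\[\Vert \tilde{\rho}(g)(f_n\otimes \xi_j)-f_n\otimes \xi_j\Vert \leq \Vert gf_n-f_n\Vert +\max_{f_n(p)\neq 0}\Vert \rho(c(g, p))\xi_j-\xi_j\Vert.\]
Theorem \ref{thm-char} thus applies to $f_n\otimes \xi_{j(n)}$ if $j(n)$ grows fast enough.

We prove assertion (iii).
A crossed representation of $G_1\times G_2$ restricts to one of $G_i$, graded by the $i$-th coordinate, with twist $\Theta_i$ say.
Since $\Theta =\Theta_1\Theta_2$, we have $\Vert \Theta \xi -\xi \Vert \leq \Vert \Theta_1\xi -\xi \Vert +\Vert \Theta_2\xi -\xi \Vert$.
The ``only if'' part follows from Theorem \ref{thm-char}.
For the ``if'' part, take a product action.
\end{proof}

\section{Proof of Theorem \ref{thm-ext}}\label{sec-ext}

We keep the notation of Theorem \ref{thm-ext}.
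By Day's convexity argument, there are probability measures $m_j$ on $N$ that are asymptotically invariant in $\ell^1$-norm under each map $k\mapsto k_0gkg^{-1}$, where $k_0\in N$ and $g\in G$.

\begin{lem}\label{lem-lift}
Suppose that $\Gamma \act X$ is stable.
Then $G\act X\times Y_G$ has flips satisfying {\rm (F1)}, {\rm (F2)}, and {\rm (F3)} over $X$.
\end{lem}

\begin{proof}
We spread each element of $\Gamma$ over its fiber in $G$, as in Tucker-Drob's lifting of means (\cite[Theorem 13 (viii)]{td}).
Fix a section $\sfs \colon \Gamma \to G$.
For $\gamma \in \Gamma$, let $\nu_\gamma^j$ be the image of $m_j$ under $k\mapsto \sfs(\gamma)k$.
Let $g\in G$ and write $\gamma'=q(g)\gamma q(g)^{-1}$.
We have $g\sfs(\gamma)kg^{-1}=\sfs(\gamma')k_0gkg^{-1}$ with $k_0=\sfs(\gamma')^{-1}g\sfs(\gamma)g^{-1}\in N$.
Hence
\begin{equation}\label{eq-fiber}
\Vert g\cdot \nu_\gamma^j-\nu_{\gamma'}^j\Vert_1\to 0\quad \textrm{as}\ j\to \infty.
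\end{equation}
For a flip $v=\bigsqcup_\gamma \{ \gamma \} \times D_\gamma$ of $\Gamma \act X$, set
\[v^j=\bigsqcup_{\gamma \in \Gamma}\{ \, (h, x, y)\mid x\in D_\gamma,\ (h, y)\in S(\nu_\gamma^j)\, \}.\]
In the $\gamma$-th piece we have $q(h)=\gamma$.
Since $v$ is a flip, each of $x$ and $hx=\gamma x$ determines $\gamma$.
By Lemma \ref{lem-clock} (i), $s$ and $r$ are then injective on $v^j$.
Their images lie over $s(v)$ and $r(v)$, so $v^j$ is a flip.

By Lemma \ref{lem-clock} (ii), we have $|v^j|\geq |v|/2$, and $|v^j[1_B]|\leq |v[1_B]|$ for $B\subset X$.
Comparing both $g\cdot v^j$ and $v^j$ with $(q(g)\cdot v)^j$ and using Lemma \ref{lem-clock}, we obtain
\[|g\cdot v^j\sd v^j|\leq |q(g)\cdot v\sd v|+4\sum_{\gamma \in \Gamma}\mu(D_\gamma)\Vert g\cdot \nu_\gamma^j-\nu_{\gamma'}^j\Vert_1.\]
The sum tends to $0$ as $j\to \infty$, by (\ref{eq-fiber}) and dominated convergence.
Now take flips $v_n$ of $\Gamma \act X$ from Lemma \ref{lem-flip} (i).
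If $j(n)$ grows fast enough, then the flips $v_n^{j(n)}$ have the required properties.
\end{proof}

\begin{lem}\label{lem-not-t}
Suppose that $(G, N)$ does not have property (T).
Then for some p.m.p.\ action $G\act Y$, the action $G\act X\times Y$ has flips satisfying {\rm (F1)}, {\rm (F2)}, and {\rm (F3)} over $X$.
\end{lem}

\begin{proof}
Let $\rho_0$ be a representation of $G$ with an a.i.\ sequence of unit vectors $(u_n)_n$ and with no non-zero $N$-invariant vector.
For fixed $n$, every weak cluster point of the sequence $(\sum_km_j(k)\rho_0(k)u_n)_j$ is $N$-invariant, and hence is $0$.
Lemma \ref{lem-tensor} thus applies with $\nu_j=m_j$.
By Lemma \ref{lem-vxi}, we obtain flips of $Y=Y_G\times \Omega$ that satisfy (F1) and (F2) and lie in $N\times Y$.
Their inverse images in $G\times X\times Y$ satisfy (F3) over $X$, because $N$ acts trivially on $X$.
\end{proof}

The last lemma holds for every normal subgroup $N$.
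It extends \cite[Theorem 1.1 (ii)]{kida-srt}, whose proof also applies property (T) to functions on the groupoid.

\begin{lem}\label{lem-t}
Suppose that $(G, N)$ has property (T).
Let $G\act Z$ be an ergodic stable p.m.p.\ action, and let $\bar{Z}$ be the space of ergodic components of $N\act Z$.
Then the action $\Gamma \act \bar{Z}$ is ergodic and stable.
\end{lem}

\begin{proof}
Ergodicity is clear.
Take flips $v_n\subset G\times Z$ satisfying (F1)--(F3).
Let $f_n$ be the projection of $1_{v_n}$ to the space of $N$-invariant vectors in $L^2(G\times Z)$.
The orthogonal complement of that space is $G$-invariant, and by property (T) it has no a.i.\ sequence of unit vectors.
Hence $\Vert f_n-1_{v_n}\Vert_2\to 0$.
The function $f_n$ lies in the closed convex hull of the indicator functions of the flips $k\cdot v_n$ with $k\in N$.
It is therefore non-negative and satisfies
\[\sum_{h\in G}f_n(h, z)+\sum_{h\in G}f_n(h, h^{-1}z)\leq 1\quad \textrm{for a.e.}\ z.\]
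It follows that $v_n'=\{ f_n>1/2\}$ is an $N$-invariant flip.
We have $|v_n'\sd v_n|\leq 4\Vert f_n-1_{v_n}\Vert_2^2$, so $(v_n')_n$ satisfies (F1)--(F3).

Fix $n$.
For $\gamma \in \Gamma$, let $D_\gamma$ be the set of sources of $v_n'\cap (q^{-1}(\gamma)\times Z)$.
It is $N$-invariant, and we regard it as a subset of $\bar{Z}$.
The corresponding set of ranges is contained in $\gamma D_\gamma$ and has the same measure, so it equals $\gamma D_\gamma$.
Thus $\bar{v}_n=\bigsqcup_\gamma \{ \gamma \} \times D_\gamma$ is a flip of $\Gamma \act \bar{Z}$.
For $g\in G$ and $B\subset \bar{Z}$, we have
\[|\bar{v}_n|=|v_n'|,\quad |q(g)\cdot \bar{v}_n\sd \bar{v}_n|\leq |g\cdot v_n'\sd v_n'|\quad \textrm{and}\quad |\bar{v}_n[1_B]|=|v_n'[1_B]|.\]
Lemma \ref{lem-flip} (ii) completes the proof.
\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm-ext} and Corollary \ref{cor-ext}]
The center of $G$ acts trivially on $Y_G$, so assertion (ii) follows from Lemma \ref{lem-lift} and Theorem \ref{thm-lim}.
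For the ``if'' part of assertion (i), combine Theorem \ref{thm-lim} either with Lemma \ref{lem-lift}, applied to the stable extension of $\Gamma \act X$, or with Lemma \ref{lem-not-t}.
The ``only if'' part follows from Lemma \ref{lem-t}, since every $G$-equivariant map $Z\to X$ factors through $\bar{Z}$.

By Lemma \ref{lem-flip} (i) and Theorem \ref{thm-lim}, a group with an ergodic stable action also has a free one, as was first shown in \cite[Theorem 1.4]{kida-srt}.
Corollary \ref{cor-ext} is therefore the case of assertion (i) in which $X$ is a point.
\end{proof}

\section{Proof of Theorem \ref{thm-coc}}\label{sec-coc}

As in \cite{kida-inn}, the obstruction comes from a property (T) group with infinite center.
Put $C=\Z /2\Z$, $A=\bigoplus_\N C$ and $K=\prod_\N C\supset A$, written additively.
For $a\in A$ and $k\in K$, set $\langle a, k\rangle =\sum_ia_ik_i\in C$.
By \cite[Appendix A]{ktd-fc}, there is a countable group $E$ with property (T) whose center is $A$.
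Put $\Lambda =E/A$, choose a section $\sfs \colon \Lambda \to E$ with $\sfs(e)=e$, and let $\tau(\gamma, \delta)=\sfs(\gamma)\sfs(\delta)\sfs(\gamma \delta)^{-1}\in A$ be the associated 2-cocycle.
The following is a form of dimension shifting.

\begin{lem}\label{lem-cob}
There are a free ergodic p.m.p.\ action $\Lambda \act X$ and a measurable map $b\colon \Lambda \times X\to K$ such that
\begin{equation}\label{eq-cob}
b(\gamma, \delta x)+b(\delta, x)+b(\gamma \delta, x)=\tau(\gamma, \delta)\quad \textrm{for all}\ \gamma, \delta \in \Lambda \ \textrm{and}\ x\in X.
\end{equation}
\end{lem}

\begin{proof}
The group $E$ acts by automorphisms on the compact group of maps $f\colon E\to K$ with $f(e)=0$, through $(gf)(h)=f(g^{-1}h)+f(g^{-1})$.
Let $X'$ consist of those $f$ with $f(ha)=f(h)+a$ for all $h\in E$ and $a\in A$.
This is an $E$-invariant coset of a closed subgroup, so its Haar measure is $E$-invariant.
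The group $A$ acts trivially on $X'$.
The map $\kappa(g, f)=f(g^{-1})$ is a 1-cocycle, and $\kappa(a, f)=a$ for $a\in A$ and $f\in X'$.
Hence $b(\gamma, f)=\kappa(\sfs(\gamma), f)$ satisfies (\ref{eq-cob}).
For $X$, take almost any ergodic component of the product of $X'$ with a free action of $\Lambda$.
\end{proof}

\noindent \textbf{The 2-cocycle.}
Let $A$ act on $K$ by translation, and let $\calr$ be the equivalence relation of the free ergodic action $A\times \Lambda \act K\times X$.
It has $\calr_0$ as a direct factor and is thus stable.
Write $(d, \gamma; k, x)$ for the element of $\calr$ with source $(k, x)$ and range $(k+d, \gamma x)$.
For $g=(d, \gamma; k+d', \delta x)$ and $h=(d', \delta; k, x)$, define
\[\sigma(g, h)=\langle \tau(\gamma, \delta), k\rangle +\langle d', b(\gamma, \delta x)\rangle.\]
This vanishes if $g$ or $h$ is a unit.
To check the cocycle identity, take a composable triple $g$, $h$, $l$ with group components $(d, \gamma)$, $(d', \delta)$, $(d'', \epsilon)$, where $l$ has source $(k, x)$.
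Consider the sum $\sigma(g, h)+\sigma(gh, l)+\sigma(h, l)+\sigma(g, hl)$.
The terms involving $k$ cancel because $\tau$ is a 2-cocycle, and the term $\langle d', b(\gamma, \delta \epsilon x)\rangle$ occurs twice.
What remains is
\[\langle d'',\ \tau(\gamma, \delta)+b(\gamma \delta, \epsilon x)+b(\delta, \epsilon x)+b(\gamma, \delta \epsilon x)\rangle,\]
which is $0$ by (\ref{eq-cob}).
Thus $\sigma \in Z^2(\calr, C)$.

\medskip

\noindent \textbf{No extension is stable.}
A p.m.p.\ action of $\calr$ amounts to a p.m.p.\ extension $A\times \Lambda \act (Z, \zeta)$ of $K\times X$.
Let $k(z)\in K$ be the image of $z\in Z$.
The central extension in question is $\calg =C\times \tilde{\calr}$, with product $(c, g)(c', h)=(c+c'+\sigma(g, h), gh)$.
For $a\in A$ and $\gamma \in \Lambda$, let $\iota(a\sfs(\gamma))$ be the element of the full group $[\calg]$ whose arrow with source $z$ is
\[\bigl( \langle a, k(z)\rangle,\ (0, \gamma; z)\bigr).\]
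By the formula for $\sigma$, the map $\iota \colon E\to [\calg]$ is a homomorphism.

Suppose that $\calg \simeq \calg \times \calr_0$.
Realize $\calr_0$ as the tail relation on $\prod_\N C$.
Switching its $n$-th coordinate gives $V_n\in [\calg]$ and $B_n\subset Z$ with the following properties:
The transformation $V_n^\circ$ maps $B_n$ onto $Z\setminus B_n$, the sequence $(V_n)_n$ asymptotically commutes with each element of $[\calg]$, and $(B_n)_n$ is asymptotically invariant under each element of $[\calg]$.

Apply property (T) to the conjugation representation of $E$ on $L^2(\calg)$ and the indicator functions of the $V_n$.
These vectors approach the space of invariant vectors, so the commutation of $V_n$ with $\iota(E)$ is asymptotically uniform.
Let $d_n(z)\in A$ be the $A$-component of the arrow of $V_n$ with source $z$.
For $a\in A$, the elements $V_n\iota(a)$ and $\iota(a)V_n$ agree at $z$ exactly when $\langle a, d_n(z)\rangle =0$.
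Therefore
\[\varepsilon_n:=\sup_{a\in A}\zeta(\{ \, z\mid \langle a, d_n(z)\rangle \neq 0\, \})\to 0.\]
Averaging over the elements $a$ supported in $\{ 1,\ldots, j\}$ and letting $j\to \infty$, we obtain $\zeta(\{ d_n\neq 0\})\leq 2\varepsilon_n$.
Hence $V_n^\circ z\in \Lambda z$ outside a set whose measure tends to $0$.

By property (T) of $\Lambda$, there are $\Lambda$-invariant sets $B_n'$ with $\zeta(B_n\sd B_n')\to 0$.
The last paragraph gives $\zeta(V_n^\circ B_n'\sd B_n')\to 0$, and hence $\zeta(V_n^\circ B_n\sd B_n)\to 0$.
This contradicts $V_n^\circ B_n=Z\setminus B_n$, and Theorem \ref{thm-coc} is proved. \qed

\end{document}
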